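# Large deviations for the gaps between reduced residues

Claude

*Autonomous unpublished manuscript*

**Abstract.** The gaps between consecutive integers coprime to $q$, divided by their mean, have all moments bounded uniformly in $q$. A conjecture attributed to Erdős asserts that some exponential moment is bounded as well. We show that this is false when $q$ is the product of the primes up to $z$. We also find the density at which it first fails. The conjecture is true if the prime factors of $q$ come from a set of density less than $\frac12$. For products of primes $\equiv3\pmod 4$, the largest possible proportion of gaps exceeding $\lambda$ times the mean has logarithm of exact order $-\lambda\sqrt{\log\log\lambda/\log\lambda}$.

## 1. Introduction

This paper concerns the frequency of long gaps between reduced residues. Let $1=a_1<a_2<\cdots$ be the positive integers coprime to $q$, let $g_i=a_{i+1}-a_i$, and put $P=\phi(q)/q$, so that the mean gap is $1/P$. Define
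$$
G_q(\lambda)=\frac1{\phi(q)}\,\#\{1\le i\le\phi(q):\ Pg_i\ge\lambda\}.
$$
If each integer were coprime to $q$ independently, with small probability $P$, then $G_q(\lambda)$ would be about $e^{-\lambda}$.

In 1940 P. Erdős [3] conjectured that $Pg_i$ has bounded mean square. C. Hooley [9] bounded the moments of order less than $2$, and showed that $G_q(\lambda)\to e^{-\lambda}$ for fixed $\lambda$ as $P\to0$. H. L. Montgomery and R. C. Vaughan [17] then proved that, for every $k>0$,
$$
\frac1{\phi(q)}\sum_{i=1}^{\phi(q)}(Pg_i)^k\ll_k1. \tag{1.1}
$$
A stronger conjecture, also attributed to Erdős, is that for some absolute constant $c>0$
$$
\frac1{\phi(q)}\sum_{i=1}^{\phi(q)}\exp(cPg_i)\ll1. \tag{1.2}
$$
(For this circle of questions see Chapter 8 and the Appendix of [16].) Equivalently, $G_q(\lambda)$ should decay exponentially in $\lambda$, uniformly in $q$.

If (1.2) held then Jacobsthal's function $g(q)=\max_i g_i$ would be $\ll P^{-1}\log q$. When $q$ is the product of the primes up to $z$, this bound is $\ll z\log z$. The longest gaps known to us are those of K. Ford, B. Green, S. Konyagin, J. Maynard and T. Tao [4], as lengthened in 2026 by the tilted sieve (see T. Freiberg's account [5]). They have length $o(z\log z)$, and so do not contradict (1.2). We shall instead count shorter gaps, and show that there are too many of them.

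Throughout, $\log_j$ denotes the $j$-fold iterated logarithm.

### 1a. Failure of the conjecture

**Theorem 1.1.** *Fix $c>0$. If $z$ is sufficiently large and $q=\prod_{p\le z}p$, then*
$$
\frac1{\phi(q)}\sum_{i=1}^{\phi(q)}\exp(cPg_i)\ge\exp\Big(\frac{cz}{4\log z}\Big).
$$
*In particular there is no $c>0$ for which (1.2) holds.*

The exponential law fails over a wide range of $\lambda$, by a factor of almost $\log\lambda$ in the exponent.

**Theorem 1.2.** *Fix $0<\epsilon\le\frac12$. Let $z$ be large and $q=\prod_{p\le z}p$. Uniformly for $z^\epsilon\le\lambda\le z^{1-\epsilon}$ we have*
$$
G_q(\lambda)\ge\exp\Big(-C_\epsilon\,\frac{\lambda}{\log\lambda}\,\frac{(\log_2\lambda)^2}{\log_3\lambda}\Big).
$$

### 1b. Thinner sets of primes

The conjecture becomes true if $q$ has fewer prime factors.

**Theorem 1.3.** *Fix $0<\kappa<\frac12$ and $A\ge1$. There is a constant $c>0$ such that (1.2) holds uniformly for all $q$ satisfying*
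$$
\prod_{\substack{w\le p<z\\ p\mid q}}\Big(1-\frac1p\Big)^{-1}\le\Big(\frac{\log z}{\log w}\Big)^{\kappa}\Big(1+\frac A{\log w}\Big)\qquad\text{for all } 2\le w<z. \tag{1.3}
$$

This applies, for instance, when the prime factors of $q$ lie in fewer than half of the reduced classes to a fixed modulus. The constant $\frac12$ is best possible. At the boundary we can determine the order of the large deviations exactly. Let $\mathcal Q$ be the set of integers $q>1$ all of whose prime factors are $\equiv3\pmod4$.

**Theorem 1.4.** *There are absolute constants $C>c>0$ such that, for all large $\lambda$,*
$$
\exp\Big(-C\lambda\sqrt{\frac{\log_2\lambda}{\log\lambda}}\Big)\le\sup_{q\in\mathcal Q}G_q(\lambda)\le\exp\Big(-c\lambda\sqrt{\frac{\log_2\lambda}{\log\lambda}}\Big).
$$

These results describe how the constant in (1.1) depends on $k$. Let $m_k(q)$ be the $k$-th root of the left side of (1.1). An exponential distribution would give $m_k(q)\asymp k$.

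**Corollary 1.5.** *For large $k$,*
$$
\sup_q m_k(q)\gg\frac{k\log k\,\log_3k}{(\log_2k)^2}\qquad\text{and}\qquad\sup_{q\in\mathcal Q}m_k(q)\asymp k\sqrt{\frac{\log k}{\log_2k}}.
$$

*Remarks.*

- We do not prove an upper bound matching Theorem 1.2. Such a bound, if valid for all $q$ and $\lambda$, would give $g(q)\le(\log q)^{1+o(1)}$. The exponent $2$ in H. Iwaniec's bound (2.2) below has not been lowered.
- We do not decide whether the consequence $g(q)\ll P^{-1}\log q$ of (1.2) is true.

The lower bounds rest on an idea of H. Maier [14]: in one well-chosen residue class modulo the small primes, short intervals are sifted abnormally. Maier and C. L. Stewart [15] combined this with a sieve of Erdős–Rankin type to find intervals with few primes. W. Banks, Ford and Tao [1] analysed the random sieve by treating the small primes extremally and the larger primes probabilistically, and we follow that division.

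The closest earlier result is due to A. Jha [13]. Assuming a uniform Hardy–Littlewood conjecture, he showed that for $\lambda=(\log x)^\theta$ with $0<\theta<1$, the proportion of prime gaps exceeding $\lambda\log x$ decays exponentially at a rate less than $1$. For reduced residues $\lambda$ can be nearly as large as the length of the gap itself, and we find that the rate then tends to zero.

In §2 we set up the random sieve and deal with the primes larger than the gap. In §3 we prove the lower bounds. In §4 we obtain a lower bound for the half-dimensional sieve which is accurate very close to the sifting limit. In §5 we prove the upper bounds and Corollary 1.5.

## 2. The probabilistic framework

Neither $P$ nor $G_q$ changes if $q$ is replaced by the product of its distinct prime factors, so we assume that $q$ is square-free. Put
$$
V(z)=\prod_{p<z,\ p\mid q}\Big(1-\frac1p\Big).
$$
Given a residue class $b_p\pmod p$, we say that $p$ *removes* the integers in that class. An integer *survives* a set of primes if none of them removes it.

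If $n$ is chosen uniformly modulo $q$, then the classes $b_p\equiv-n\pmod p$, for $p\mid q$, are uniform and independent. For an integer $h\ge1$, let $H(h)$ be the probability that all of $1,\dots,h$ are removed. This is the probability that none of $n+1,\dots,n+h$ is coprime to $q$.

Counting such $n$ gap by gap, we see that $qH(h)=\sum_{i\le\phi(q)}\max(g_i-h,0)$. Therefore
$$
G_q(hP)\ge\frac{H(h)}{g(q)}\qquad\text{and}\qquad G_q(2hP)\le\frac{H(h)}{hP}. \tag{2.1}
$$
The factor $g(q)$ will be harmless, since Iwaniec [11] proved that
$$
g(q)\ll(\log q)^2. \tag{2.2}
$$

A prime $p\ge h$ removes at most one of $h$ consecutive integers. Such primes are easily handled in both directions.

**Lemma 2.1.** *Let $\mathcal S$ be a set of $N$ integers lying among $h$ consecutive integers. Let $\mathcal T$ be a finite set of primes $\ge h$, with independent uniform classes, and let $N'$ be the number of elements of $\mathcal S$ that survive $\mathcal T$. Put $v=\prod_{p\in\mathcal T}(1-1/p)$. Then for $s>-1$,*
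$$
\mathbb E\,(1+s)^{N'}\le(1+sv)^N.
$$
*In particular $\mathbb P(N'=0)\le e^{-vN}$.*

*Proof.* Suppose first that $\mathcal T=\{p\}$. Then $N'=N-1$ with probability $N/p$, and $N'=N$ otherwise. By Bernoulli's inequality,
$$
\mathbb E\,(1+s)^{N'}=(1+s)^N\Big(1-\frac{Ns}{p(1+s)}\Big)\le\Big(1+s\Big(1-\frac1p\Big)\Big)^N.
$$
Since $s(1-1/p)>-1$, the general case follows by induction on $|\mathcal T|$. For the last assertion let $s\to-1$. ∎

**Proposition 2.2.** *Let $w\le h$. Suppose that some choice of classes for the primes $p\le w$ dividing $q$ leaves at most $K$ survivors in $[1,h]$. Let $\mathcal T$ be a non-empty set of prime factors of $q$, all exceeding $h$, and suppose that $\sigma=\sum_{p\in\mathcal T}1/p$ satisfies $2K/h\le\sigma\le1$. Then*
$$
H(h)\ge4^{-w}(\sigma/15)^K.
$$

*Proof.* The given choice occurs with probability at least $\prod_{p\le w}p^{-1}\ge4^{-w}$. Let $\mathcal S$ be its set of survivors, and put $N=|\mathcal S|\le K$.

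For each injection $f:\mathcal S\to\mathcal T$, consider the event that $f(j)$ removes $j$ for every $j\in\mathcal S$, while the other primes of $\mathcal T$ remove nothing from $\mathcal S$. These events are disjoint, since each prime of $\mathcal T$ removes at most one element of $\mathcal S$. As $N/p\le\frac12$ for $p\in\mathcal T$, the event attached to $f$ has probability at least
$$
\prod_{j\in\mathcal S}\frac1{f(j)}\prod_{p\in\mathcal T}\Big(1-\frac Np\Big)\ge e^{-2N}\prod_{j\in\mathcal S}\frac1{f(j)}.
$$
Choosing the values of $f$ one at a time gives
$$
\sum_f\prod_{j\in\mathcal S}\frac1{f(j)}\ge\Big(\sigma-\frac Nh\Big)^N\ge\Big(\frac\sigma2\Big)^N.
$$
Hence $\mathcal T$ removes all of $\mathcal S$ with probability at least $(\sigma/2e^2)^N\ge(\sigma/15)^K$. ∎

Thus, when $\sigma\gg1$, each survivor costs only a constant factor in probability. To contradict (1.2) we need a sieve in which both $w$ and $K$ are $o(hP)$.

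## 3. Proofs of the lower bounds

### 3a. All the primes

We use the first stages of the Erdős–Rankin construction [18].

**Lemma 3.1.** *Let $h$ be large and $w=h/(\log h)^2$. There are classes for the primes $p\le w$ which leave at most $K$ survivors in $[1,h]$, where*
$$
K\ll\frac{h}{(\log h)^2}\,\frac{(\log_2h)^2}{\log_3h}.
$$

*Proof.* Put $u=2\log_2h/\log_3h$ and $y=h^{1/u}$, and take $b_p=0$ for $y<p\le w$. An integer in $[1,h]$ that survives these primes either has no prime factor above $y$, or has a prime factor above $w$.

The number of the first kind is $hu^{-(1+o(1))u}=h(\log h)^{-2+o(1)}$, by the estimate for smooth numbers in [2]. The number of the second kind is at most
$$
\sum_{w<p\le h}\frac hp\ll\frac{h\log_2h}{\log h}.
$$
Now take the primes $p\le y$ in turn, each time choosing a class containing at least a proportion $1/p$ of the remaining integers. This multiplies the number of survivors by at most $\prod_{p\le y}(1-1/p)\ll u/\log h$, and the lemma follows. ∎

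*Proof of Theorem 1.1.* Take $h=\lfloor z/2\rfloor$, and let $\mathcal T$ be the set of primes in $(h,2h]$, so that $\sigma\asymp1/\log h$. With $K$ as in Lemma 3.1 we have $2K/h\le\sigma$. By Proposition 2.2, (2.1) and (2.2),
$$
G_q(hP)\ge\exp\Big(-O\Big(\frac{z(\log_2z)^3}{(\log z)^2}\Big)\Big).
$$
The left side of (1.2) is at least $e^{chP}G_q(hP)$. By Mertens' theorem $hP=(\frac12e^{-\gamma}+o(1))z/\log z$. Since $\frac12e^{-\gamma}>\frac14$, the theorem follows. ∎

*Proof of Theorem 1.2.* Take $h=\lceil\lambda/P\rceil$. Then $h\asymp_\epsilon\lambda\log\lambda$ and $h\le z^{1-\epsilon/2}$. Let $\mathcal T$ be the set of primes in $(h,h^{1+\epsilon/2}]$. These all divide $q$, and $\sigma=\log(1+\epsilon/2)+o(1)$. Lemma 3.1 and Proposition 2.2 give
$$
-\log H(h)\ll_\epsilon\frac{h}{(\log h)^2}\,\frac{(\log_2h)^2}{\log_3h}\ll_\epsilon\frac{\lambda}{\log\lambda}\,\frac{(\log_2\lambda)^2}{\log_3\lambda}.
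$$
Finally $G_q(\lambda)\ge G_q(hP)\ge H(h)/g(q)$, and $\log g(q)\ll_\epsilon\log\lambda$ by (2.2). ∎

### 3b. Primes congruent to 3 modulo 4

Let $\mathcal P$ be the set of primes $\equiv3\pmod4$. Let $\mathcal M$ be the set of positive integers all of whose prime factors are $\equiv1\pmod4$. We recall that, for $x\ge2$,
$$
W(x):=\prod_{p<x,\ p\in\mathcal P}\Big(1-\frac1p\Big)\asymp\frac1{\sqrt{\log x}}\qquad\text{and}\qquad\sum_{m\le x,\ m\in\mathcal M}\frac1m\asymp\sqrt{\log x}. \tag{3.1}
$$
The classes chosen below are those used by I. Richards [19] for gaps between sums of two squares.

*Proof of the lower bound in Theorem 1.4.* Put $h=\lceil B\lambda\sqrt{\log\lambda}\,\rceil$, and let $q$ be the product of the primes of $\mathcal P$ up to $h^2$. By (3.1) we may fix the constant $B$ so that $hP\ge\lambda$ for all large $\lambda$.

Put $w=h/\log h$, and for $p\in\mathcal P$ with $p\le w$ define $b_p$ by $4b_p\equiv1\pmod p$. Suppose that $j\le h$ survives. Then $4j-1$ has a prime factor in $\mathcal P$, and every such factor exceeds $w>\sqrt{4h}$. Hence $4j-1=mp$, where $p$ is prime, $m\in\mathcal M$ and $m\le4\log h$. The number of survivors is therefore
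$$
\ll\sum_{m\le4\log h,\ m\in\mathcal M}\frac h{m\log h}\ll\frac{h\sqrt{\log_2h}}{\log h}.
$$
Apply Proposition 2.2 with $\mathcal T=\mathcal P\cap(h,h^2]$, for which $\sigma=\frac12\log2+o(1)$. We obtain
$$
-\log H(h)\ll\frac{h\sqrt{\log_2h}}{\log h}\ll\lambda\sqrt{\frac{\log_2\lambda}{\log\lambda}}.
$$
Since $g(q)\ll h^4$, the result follows from (2.1). ∎

## 4. The half-dimensional sieve near its limit

In this section $p$ and $r$ denote primes in $\mathcal P$. Define
$$
A^\pm(D,z)=\#\{1\le n\le D:\ n\equiv\pm1\ (\mathrm{mod}\ 4),\ \ p\nmid n\text{ for all }p<z\}.
$$
These are the classical extremal examples for the half-dimensional sieve (see Iwaniec [10]). The classes of §3b, used for all $p<z$, leave exactly $A^-(4h,z)$ survivors in $[1,h]$.

We need to know that no other choice leaves appreciably fewer, even when $h/z$ is a small power of $\log h$. In that range the error term in the general Rosser–Iwaniec theorem exceeds the main term. We therefore run Rosser's iteration directly against the examples.

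**Proposition 4.1.** *Let $3\le z\le h$. For every choice of classes for the primes $p<z$ in $\mathcal P$, the number of survivors in $[1,h]$ is at least*
$$
A^-(4h,z)-O(h/\log h).
$$

We first record the consequence that we shall use.

**Corollary 4.2.** *There is an absolute constant $L_0\ge 2$ with the following property. Let $q\in\mathcal Q$, let $h$ be large, and let $\sqrt h\le z\le h/L_0$. For every choice of classes for the primes $p<z$ dividing $q$, the number $N$ of survivors in $[1,h]$ satisfies*
$$
N\gg\frac{V(z)}{W(z)}\cdot\frac{h\sqrt{\log(h/z)}}{\log h}\asymp hV(z)\sqrt{\frac{\log(h/z)}{\log h}}.
$$

*Proof.* The integers $mp$ with $m\in\mathcal M$, $m\le h/z$ and $2h/m<p\le4h/m$ are distinct, and all are counted by $A^-(4h,z)$. So by (3.1),
$$
A^-(4h,z)\gg\frac{h\sqrt{\log(h/z)}}{\log h}.
$$
If $L_0$ is large then this exceeds twice the error term in Proposition 4.1.

Now give independent uniform classes to the primes $p<z$ of $\mathcal P$ that do not divide $q$. The expected number of survivors becomes $NW(z)/V(z)$. Every outcome has at least $\frac12A^-(4h,z)$ survivors, and the corollary follows. ∎

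The proof of Proposition 4.1 needs a function which decreases under two steps of the iteration. For $D\ge1$, $z\ge3$ and a constant $\alpha$ to be chosen, put
$$
u=\log(eD),\qquad t=\min\Big(\frac12,\frac{\log z}u\Big),\qquad B(D,z)=2tDu^{-\alpha}.
$$

**Lemma 4.3.** *There are constants $\alpha\in(1,\frac32)$ and $D_0$ such that, for $D\ge D_0$ and $z\ge\frac12\log D$,*
$$
\sum_{\substack{r<p<z\\ p\le\sqrt D}}B\Big(\frac D{pr},r\Big)\le0.96\,B(D,z).
$$

*Proof.* Write $x=(\log p)/u$ and $y=(\log r)/u$, so that $0<y<x\le t$. Then
$$
B\Big(\frac D{pr},r\Big)=Du^{-\alpha}\,\frac{k_\alpha(x,y)}{pr},\qquad\text{where}\quad k_\alpha(x,y)=\frac1{(1-x-y)^{\alpha}}\min\Big(1,\frac{2y}{1-x-y}\Big).
$$
So we must show that $\Sigma:=\sum k_\alpha(x,y)/(pr)\le1.92\,t$.

We begin with the corresponding integral
$$
J_\alpha(t)=\int_0^t\int_0^xk_\alpha(x,y)\,\frac{dy}y\,\frac{dx}x.
$$
Splitting the inner integral at $y=(1-x)/3$, we find that $J_1(t)=\int_0^tj(x)\,dx$, where
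$$
j(x)=\begin{cases}\dfrac2{(1-x)(1-2x)}&\text{if }x\le\frac14,\\[3mm]\dfrac1{x(1-x)}\Big(1+\log\dfrac{2x}{1-2x}\Big)&\text{if }\frac14\le x<\frac12.\end{cases}
$$
The function $j$ is continuous and increasing. On the second range this amounts to the inequality $1+\log\frac{2x}{1-2x}\le\frac{1-x}{(1-2x)^2}$, which holds because the left side is at most $\frac{2x}{1-2x}$. Hence $J_1(t)\le2tJ_1(\frac12)$. Bounding $1/(x(1-x))$ by $16/3$ in the logarithmic term, we get
$$
J_1(\tfrac12)\le2\log\tfrac32+\log3+\tfrac83\log2<3.76.
$$
Thus $J_1(t)\le7.52\,t$.

If $t\le\frac14$ then $J_\alpha(t)\le2^{\alpha-1}J_1(t)$. If $t\ge\frac14$ then $J_\alpha(t)-J_1(t)\le J_\alpha(\frac12)-J_1(\frac12)$, which tends to $0$ as $\alpha\to1^+$ by dominated convergence. We may therefore fix $\alpha\in(1,\frac32)$ such that
$$
J_\alpha(t)\le7.6\,t\qquad\text{for }0<t\le\tfrac12. \tag{4.1}
$$

To compare $\Sigma$ with the integral, fix $0<\delta<\frac14$ and divide the terms into three groups.

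(i) *Terms with $x\le\delta t$.* Here $k_\alpha(x,y)\ll y$. These terms contribute
$$
\ll\frac1u\sum_{\log p\le\delta tu}\frac1p\sum_{r<p}\frac{\log r}r\ll\frac1u\sum_{\log p\le\delta tu}\frac{\log p}p\ll\delta t.
$$

(ii) *Terms with $1-x-y\le\delta$.* Here $t\ge x>y\ge\frac14$. Group the primes according to $i=\lfloor\log(\sqrt D/p)\rfloor$ and $i'=\lfloor\log(\sqrt D/r)\rfloor$. The reciprocals of the primes in each group sum to $O(1/u)$, and $u(1-x-y)\ge1+i+i'$. So these terms contribute
$$
\ll u^{\alpha-2}\sum_{1+i+i'\le\delta u}(1+i+i')^{-\alpha}\ll\delta^{2-\alpha}\ll\delta^{1/2}t.
$$

(iii) *The remaining terms.* Let $\nu$ be the measure on $[0,1]$ with mass $(\log p)/(ptu)$ at the point $(\log p)/(tu)$. Mertens' theorem for the progression $3\pmod4$ gives $\nu([0,\xi])=\xi/2+O(1/(tu))$. Our hypothesis on $z$ ensures that $tu\to\infty$ as $D\to\infty$. The remaining terms contribute at most
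$$
t\iint\frac{k_\alpha(t\xi,t\eta)}{t\xi\eta}\,d\nu(\xi)\,d\nu(\eta),
$$
where the integral is over the polygon $0\le\eta\le\xi\le1$, $\xi\ge\delta$, $t(\xi+\eta)\le1-\delta$. There the integrand is bounded and Lipschitz, with constants depending on $\delta$ but not on $t$. We may therefore replace $\nu$ by half of Lebesgue measure, at the cost of $o(1)$ in the integral, uniformly in $t$. So these terms contribute at most $\frac14J_\alpha(t)+o(t)$.

By (4.1) we conclude that $\Sigma\le(1.9+O(\delta^{1/2})+o(1))\,t$. Taking $\delta$ small and then $D_0$ large proves the lemma. ∎

*Proof of Proposition 4.1.* Let $S^+(D,z)$ and $S^-(D,z)$ be the largest and smallest numbers of integers that can survive the primes $p<z$, over all choices of classes and all half-open real intervals of length $D/4$.

Classify the removed integers by the least prime $p$ that removes them, and write them as $b_p+pm$. Then $m$ runs over an interval of length $D/(4p)$ and avoids one class modulo each $r<p$. Hence
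$$
S^+(D,z)\le\frac D4+1-\sum_{p<z}S^-\Big(\frac Dp,p\Big),\qquad S^-(D,z)\ge\frac D4-1-\sum_{p<z}S^+\Big(\frac Dp,p\Big).
$$
Division by $p$ interchanges the classes $\pm1\pmod4$. So in the same way, for some $|\theta_\pm|\le1$,
$$
A^\pm(D,z)=\frac D4+\theta_\pm-\sum_{p<z}A^\mp\Big(\frac Dp,p\Big).
$$
Putting $E^+=S^+-A^+$ and $E^-=A^--S^-$, we obtain
$$
E^\pm(D,z)\le2+\sum_{p<z}E^\mp\Big(\frac Dp,p\Big). \tag{4.2}
$$
Every positive integer $\equiv-1\pmod4$ has a prime factor in $\mathcal P$. Thus $A^-(D/p,p)=0$ when $p>\sqrt D$, and then $E^-(D/p,p)\le0$. Applying (4.2) twice gives
$$
E^+(D,z)\le2+2\sqrt D+\sum_{\substack{r<p<z\\ p\le\sqrt D}}E^+\Big(\frac D{pr},r\Big). \tag{4.3}
$$

We claim that $E^+(D,z)\le CB(D,z)$ for all $D\ge1$ and $z\ge3$, if $C$ is a large enough constant. Note that $B(D,z)\ge Du^{-\alpha-1}\gg\sqrt D$. If $D<D_0$, the claim follows from $E^+(D,z)\le D/4+1$. If $z<\frac12\log D$, then inclusion–exclusion shows that both $S^+(D,z)$ and $A^+(D,z)$ are within $2^{\pi(z)}\le\sqrt D$ of $\frac14DW(z)$, and the claim follows again.

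In the remaining case we use induction on $\lfloor\log D\rfloor$. By (4.3) and Lemma 4.3,
$$
E^+(D,z)\le4\sqrt D+0.96\,CB(D,z)\le CB(D,z).
$$
This proves the claim.

In particular $E^+(D,z)\ll D(\log eD)^{-\alpha}$. For $3\le z\le D$, (4.2) now shows that $E^-(D,z)$ is at most a constant times
$$
1+\sum_{p\le D}\frac{D}{p(\log(eD/p))^\alpha}\ll\frac{D\log_2(3D)}{(\log D)^\alpha}+\frac D{\log D}\sum_{i\ge0}\frac1{(1+i)^\alpha}\ll\frac D{\log D}.
$$
Here we separated the primes $p\le\sqrt D$, and grouped the others according to $i=\lfloor\log(D/p)\rfloor$. Taking $D=4h$ proves the proposition. ∎

## 5. Proofs of the upper bounds

Given a large $\lambda$, we shall always take $h=\lfloor\lambda/(2P)\rfloor$. Then $h$ is large, and by (2.1),
$$
\frac\lambda2-1\le hP\le\frac\lambda2\qquad\text{and}\qquad G_q(\lambda)\le H(h). \tag{5.1}
$$

### 5a. Density less than one half

*Proof of Theorem 1.3.* In dimension $\kappa<\frac12$ the Rosser–Iwaniec sieve has sifting limit $1$, and its lower bound function satisfies $f_\kappa(1)>0$ (see [12], or Chapter 11 of [6]). We use it with level $h$, sifting by the primes $p<h$ dividing $q$. Under (1.3) it states that, for every choice of classes, the number $N$ of survivors in $[1,h]$ satisfies
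$$
N\ge(f_\kappa(1)+o(1))\,hV(h)-\#\{d\le h:\ d\mid q\}.
$$
The $o(1)$ tends to $0$ as $h\to\infty$, at a rate depending only on $\kappa$ and $A$.

The standard upper bound for sums of non-negative multiplicative functions ([8], Theorem 01) gives
$$
\#\{d\le h:\ d\mid q\}\ll\frac h{\log h}\prod_{p\le h,\ p\mid q}\Big(1+\frac1p\Big)\ll\frac h{V(h)\log h}.
$$
Since $V(h)\gg(\log h)^{-\kappa}$ and $\kappa<\frac12$, this is $o(hV(h))$. Hence $N\gg hV(h)$.

Apply Lemma 2.1 to the primes $p\ge h$ dividing $q$, for which $v=P/V(h)$. It gives $H(h)\le\exp(-c_1hP)$ for some $c_1>0$. By (5.1) we deduce that $G_q(\lambda)\ll e^{-c_1\lambda/2}$, and so (1.2) holds for any $c<c_1/2$. ∎

### 5b. Density one half

Now the sieve is useful only for the primes below $h/L_0$, and it improves as we stop earlier. We must show that the primes between the stopping point and $h$ are unlikely to remove many of the survivors.

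**Proposition 5.1.** *There is an absolute constant $c>0$ such that, for all $q\in\mathcal Q$ and all large $h$,*
$$
H(h)\le\exp(-h^{4/5})+\exp(-chP), \tag{5.2}
$$
*and*
$$
H(h)\le2\exp\Big(-chP\sqrt{\frac{\log_2h}{\log h}}\Big). \tag{5.3}
$$

*Proof.* Let $\sqrt h\le z\le h/L_0$, and condition on the classes for the primes below $z$. All the bounds below are uniform in these classes. Let $\mathcal S$ be the set of survivors in $[1,h]$, and put $N=|\mathcal S|$. For each prime $p\mid q$ with $z\le p<h$, let $X_p$ be the number of elements of $\mathcal S$ that $p$ removes. The $X_p$ are independent.

If $\sum X_p\le N/2$, then at least $N/2$ integers are left for the primes $p\ge h$. Since $V(h)\le V(z)$, Lemma 2.1 shows that the conditional probability of removing all of $[1,h]$ is at most
$$
\mathbb P\Big(\sum_pX_p>\frac N2\Big)+\exp\Big(-\frac{NP}{2V(z)}\Big). \tag{5.4}
$$

To prove (5.2), take $z=h^{9/10}$. Then $N\gg hV(z)$ by Corollary 4.2, so the second term of (5.4) is acceptable. Put $\theta=z/(2h)$. Since $0\le\theta X_p\le1$ and $\mathbb EX_p=N/p$, we have $\mathbb Ee^{\theta X_p}\le1+2\theta N/p$. Also $\sum_{z\le p<h}1/p\le\frac18$. By Markov's inequality the first term of (5.4) is at most $e^{-\theta N/4}$. As $\theta N\gg z/\log z$, this proves (5.2).

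To prove (5.3), let $\eta>0$ be a small absolute constant, and put
$$
w=\tfrac14\log h,\qquad L=w^\eta,\qquad z=h/L.
$$
The bound $X_p\ll L$ is now too weak. We claim instead that
$$
\log\mathbb Ee^{X_p}\ll1+\frac hp\,V(w). \tag{5.5}
$$

Let $M$ be the product of the primes $r<w$ dividing $q$, so that $M\le4^w\le p$. Put $K=\lceil h/p\rceil$, so that $K\le L+1\le w$. Taking $1\le b_p\le p$, we have $X_p\le F(b_p)$, where
$$
F(b)=\#\{0\le i<K:\ b+ip\not\equiv b_r\ (\mathrm{mod}\ r)\text{ for all primes }r\mid M\}.
$$
The function $F$ has period $M\le p$. So $\mathbb Ee^{X_p}$ is at most twice the average of $e^{F(b)}$ over $b\pmod M$.

When $b$ is uniform modulo $M$, the classes forbidden to $i$ are uniform and independent. By the upper bound sieve ([7], Theorem 2.2), the number of $i$ that survive the primes $r<K$ is always $O(KV(K))$. Now apply Lemma 2.1, with $s=e-1$, to the prime factors of $M$ in $[K,w)$. For these primes $v=V(w)/V(K)$. It follows that the average of $e^{F(b)}$ is at most $\exp(O(KV(w)))$, which proves (5.5).

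Put $R=V(z)/W(z)$. Since $q\in\mathcal Q$, the ratio $V(x)/W(x)$ is at least $1$ and is non-decreasing in $x$. Hence $R\ge1$ and $V(w)\le RW(w)\ll R/\sqrt{\log w}$. Summing (5.5), and using $\sum_{z\le p<h}1/p\ll\log L/\log h$, we obtain
$$
\sum_p\log\mathbb Ee^{X_p}\ll\frac{Rh}{\log h}\Big(1+\frac{\log L}{\sqrt{\log w}}\Big).
$$
On the other hand, Corollary 4.2 gives $N\gg Rh\sqrt{\log L}/\log h$. Therefore
$$
\sum_p\log\mathbb Ee^{X_p}\ll N\Big(\frac1{\sqrt{\log L}}+\sqrt\eta\Big),
$$
with an absolute implied constant. Fix $\eta$ so small that the sum is at most $N/4$ for all large $h$. By Markov's inequality the first term of (5.4) is then at most $e^{-N/4}$.

Since $P\le V(z)$, the whole of (5.4) is at most $2\exp(-NP/(4V(z)))$. By Corollary 4.2,
$$
\frac{NP}{V(z)}\gg hP\sqrt{\frac{\log L}{\log h}}\gg hP\sqrt{\frac{\log_2h}{\log h}},
$$
and (5.3) follows. ∎

*Proof of the upper bound in Theorem 1.4.* Take $h$ as in (5.1). If $hP\le h^{4/5}$, then (5.2) shows that $G_q(\lambda)$ is exponentially small in $\lambda$, which is more than we need. Otherwise $hP\le h\le(hP)^{5/4}$, so that $\log h\asymp\log\lambda$, and (5.3) gives the result. ∎

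*Deduction of Corollary 1.5.* For every $\lambda>0$ we have $m_k(q)\ge\lambda G_q(\lambda)^{1/k}$. For the first lower bound, take $\lambda=k\log k\,\log_3k/(\log_2k)^2$ in Theorem 1.2, with $z=\lambda^2$ and $\epsilon=\frac12$. For the second, take $\lambda=k\sqrt{\log k/\log_2k}$ in Theorem 1.4. In each case we find a $q$ with $G_q(\lambda)\ge e^{-O(k)}$, as required.

For the upper bound, put $\Lambda=Bk\sqrt{\log k/\log_2k}$, where $B$ is a large constant. The function $\sqrt{\lambda\log_2\lambda/\log\lambda}$ is increasing for large $\lambda$. So for $q\in\mathcal Q$ and $\lambda\ge\Lambda$, Theorem 1.4 gives
$$
G_q(\lambda)\le\exp\big(-4k\sqrt{\lambda/\Lambda}\big)\le(\Lambda/\lambda)^{2k}.
$$
Hence $m_k(q)^k=\int_0^\infty k\lambda^{k-1}G_q(\lambda)\,d\lambda\le2\Lambda^k$. ∎
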